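\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{lmodern, amsmath, amssymb, amsthm, enumitem}
\usepackage[a4paper, margin=1in]{geometry}
\setlist[enumerate]{label={\rm(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}

\title{Failure of biLipschitz factorisation in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

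\begin{document}
\maketitle

\begin{abstract}
For every $d\geq 4$ we construct a biLipschitz homeomorphism of $\R^d$ which is not a finite composition of $\lambda$-biLipschitz maps for any $\lambda<\sqrt3$. This answers the factorisation problem negatively in these dimensions, both in Euclidean space and on the sphere. Dimensions two and three are not settled. The homeomorphism preserves volume, is the identity outside a ball and is smooth away from one point. A stretching argument, applied to all partial compositions at once, reduces the problem to factorisations of one periodic diffeomorphism whose partial compositions are affine along certain parallel planes. These are then excluded by the growth of a Jacobian integral on a branched cover.
\end{abstract}

\section{Introduction}

This paper concerns the factorisation (or decomposition) problem, which asks whether each biLipschitz homeomorphism of $\R^d$ is a finite composition of maps that are almost isometries. The problem goes back at least to the work of Freedman and He \cite{FH}. Its appeal is that maps of small distortion are far better understood than general ones, beginning with the work of John \cite{John}. We show that the answer is negative whenever $d\geq 4$ (see Theorem \ref{T:main}). To the best of our knowledge, no counterexample was previously known in any dimension.

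The method comes from another subject. In his disproof of Lang's Flat Chain Conjecture, Tak\'a\v{c} \cite{Takac} shows that sums of Jacobians of Lipschitz maps do not exhaust $L^\infty$. He collects all the unknown maps into one Lipschitz map with values in a Hilbert space. The stretching argument of Burago and Kleiner \cite{BK} then finds a place where this map almost commutes with a translation, and there Stokes' theorem gives a contradiction. We treat the partial compositions of a hypothetical factorisation in the same way. The obstruction met at the end is new, and it is topological. We describe it in Subsection \ref{SS:straight}, after recalling the problem.

\subsection{A short introduction to the factorisation problem}

A map $g$ is \emph{$\lambda$-biLipschitz} if it changes no distance by a factor greater than $\lambda$ or smaller than $\lambda^{-1}$. A composition of $N$ such maps is $\lambda^N$-biLipschitz. The problem asks for a converse, with no restriction on $N$; see for example \cite{FM, DRS}.

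\begin{problem}\label{Prob}
Let $f$ be a biLipschitz homeomorphism of $\R^d$, or of the sphere $S^d$, and let $\lambda>1$. Are there $\lambda$-biLipschitz homeomorphisms $g_1,\dots,g_N$ with $f=g_N\circ\dots\circ g_1$?
\end{problem}

If $f$ is the end of a smooth compactly supported isotopy starting at the identity, it suffices to cut the time interval into short pieces. The difficulty lies in maps which are active at infinitely many scales.

The answer is positive for $d=1$. Freedman and He \cite{FH} studied the planar spiral $z\mapsto ze^{i\gamma\log|z|}$ and showed that, for fixed $\lambda$, the number of factors needed has order $|\gamma|$ rather than $\log|\gamma|$. Their estimate was sharpened by Gutlyanski\u{\i} and Martio \cite{GM}. Fletcher and Markovic \cite{FM} gave a positive answer for $C^1$ diffeomorphisms of spheres, and Fletcher and Vellis \cite{FV} did so for a class of planar maps which twist around Cantor sets. David, Romney and Schul \cite{DRS} proved that every biLipschitz embedding of a cube in $\R^d$ can be factorised outside a set of arbitrarily small measure.

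We shall work with the partial compositions $g_i\circ\dots\circ g_1$. The following notion records their only relevant property, and it makes sense locally.

\begin{definition}\label{D:chain}
Let $\Omega\subset\R^d$ and $f\colon\Omega\to\R^d$. An \emph{$(N,\lambda)$-chain for $f$ on $\Omega$} is a sequence of maps $F_0,\dots,F_N\colon\Omega\to\R^d$ with $F_0=\Id$, $F_N=f$ and
\[
\lambda^{-1}|F_{i-1}(a)-F_{i-1}(b)|\leq |F_i(a)-F_i(b)|\leq\lambda|F_{i-1}(a)-F_{i-1}(b)|
\]
for all $a,b\in\Omega$ and $1\leq i\leq N$.
\end{definition}

\subsection{Straight maps and a periodic obstruction}\label{SS:straight}

From now on $d\geq4$ and $k=d-3$. We write points of $\R^d$ as $\xi=(x,y)$ with $x\in\R^k$ and $y=(w,z)\in\mathbb{C}\times\R=\R^3$. We regard $\R^k$ as a subspace of $\R^d$, with first basis vector $e_1$. In $\R^3$ we fix the line $\ell=\{w=0\}$ and the point $p=(1,0)$, and we let
\[
Z=\R^k\times\ell,\qquad P=\R^k\times\{p\}.
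\]

\begin{definition}
A biLipschitz homeomorphism $F$ of $\R^d$ is \emph{straight} if there is a linear map $A\colon\R^k\to\R^d$ such that
\[
F(\xi+x)=F(\xi)+Ax\quad\text{for all $\xi\in P\cup Z$ and $x\in\R^k$.}
\]
\end{definition}

Nothing is required away from $P\cup Z$. The image of $Z$ may be a cylinder over a very complicated curve.

\begin{theorem}\label{T:periodic}
There is a smooth biLipschitz diffeomorphism $G$ of $\R^d$, equal to the identity near $P\cup Z$ and commuting with the translations of a lattice, with the following property. For no $N\in\N$ and $\lambda<\sqrt3$ is there an $(N,\lambda)$-chain for $G$ on $\R^d$ consisting of straight maps.
\end{theorem}

For $d=4$ the set $P$ is a line. In each period, $G$ is obtained by taking one piece of this line, carrying it once around the plane $Z$, and sweeping it over a two-sphere which links \emph{another piece of the same line}. This is an instance of the barbell diffeomorphisms of Budney and Gabai \cite{BG}. On a cover branched along $Z$ the two pieces lie on different lifts of $P$, so their linking can be measured by the integral of a Jacobian. The idea of recording self-linking together with a class in the fundamental group is familiar from the invariant of Dax \cite{Dax}. We construct $G$ and compute the integral directly.

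The integral grows linearly along $P$ for $G$, and vanishes for the identity. The main point is that one factor of small distortion changes it only by a bounded amount. Roughly, if $P$ and $Z$ are at distance $r$, then a curve which starts on $P$, goes around $Z$, returns to $P$ and ends on $Z$ has length at least $3r$. A map of small distortion cannot produce such a curve from a shortest segment. This is the origin of the constant $\sqrt3$.

\subsection{Connecting the obstruction to factorisation and further discussion}

The map $G$ is smoothly isotopic to the identity, and it can be factorised. Theorem \ref{T:periodic} says that some partial composition must then bend one of the planes parallel to $\R^k$ in $P\cup Z$. Near these planes $G$ is the identity. We may therefore insert much smaller copies of $G$ there without increasing the biLipschitz constant. This forces further bending at a smaller scale, and a fixed number of factors cannot sustain it indefinitely. Write $B$ for the open unit ball of $\R^d$.

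\begin{theorem}\label{T:uniform}
There is a constant $L$ with the following property. For every $d\geq4$, $N\in\N$ and $\lambda<\sqrt3$ there is a smooth, volume preserving, $L$-biLipschitz diffeomorphism of $\R^d$, supported in $B$, which has no $(N,\lambda)$-chain on $B$.
\end{theorem}

The stretching argument behind Theorem \ref{T:uniform} originates with Burago and Kleiner \cite{BK} and McMullen \cite{McM}. It was applied to several maps simultaneously by Dymond, Kalu\v{z}a and Kopeck\'a \cite{DKK}, and in the Hilbert space form described above by Tak\'a\v{c} \cite{Takac}. Our setting differs in two respects:
\begin{enumerate}
\item we need invariance along $k$-dimensional planes rather than along one direction,
\item the next scale may be inserted only where the map constructed so far is the identity.
\end{enumerate}
For these reasons we replace the stretching of a pair of points by a weighted quadratic energy. An infimal energy which increases with each new frequency also appears in the work of Suragan \cite{Suragan} on Jacobians of Sobolev maps.

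Placing the maps of Theorem \ref{T:uniform} in disjoint balls gives our main result.

\begin{theorem}\label{T:main}
Let $d\geq4$. There is a volume preserving biLipschitz homeomorphism $f$ of $\R^d$, supported in $B$, smooth on $\R^d\setminus\{0\}$ and differentiable at $0$, such that the following holds. For no $N\in\N$ and $\lambda<\sqrt3$ does $f$ have an $(N,\lambda)$-chain on a neighbourhood of $0$. In particular, Problem \ref{Prob} has a negative answer in $\R^d$.
\end{theorem}

The example transfers to every Riemannian manifold of dimension at least four, and in particular to $S^d$ (Corollary \ref{C:manifold}). Thus in these dimensions the $C^1$ hypothesis of \cite{FM} cannot be weakened to biLipschitz and everywhere differentiable.

Our obstruction needs three dimensions transverse to $P$ and one along it, and we obtain nothing for $d=2,3$. Nor do we address the analogous problem for quasiconformal maps in space, for which see Gehring \cite{Gehring}. The energy used below need not be bounded for such maps.

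\subsection{Structure of the paper}

Section \ref{S:prel} introduces the branched cover and the background results we use. In Section \ref{S:winding} we define the winding of a straight map and show that factors of small distortion change it by a bounded amount. Section \ref{S:G} constructs $G$ and proves Theorem \ref{T:periodic}. The stretching argument, and with it Theorem \ref{T:uniform}, is the subject of Section \ref{S:iteration}. Section \ref{S:final} contains the proof of Theorem \ref{T:main} and its version on manifolds.

\section{Preliminaries}\label{S:prel}

\subsection{Chains}

All members of an $(N,\lambda)$-chain are $\lambda^N$-biLipschitz. If $\Omega=\R^d$, they are homeomorphisms of $\R^d$ by invariance of domain. Chains can be restricted to subsets and conjugated by translations and dilations. An $(N,\lambda)$-chain gives an $(N',\lambda')$-chain for all $N'\geq N$ and $\lambda'\geq\lambda$, by repeating the last map. Constants may be added to $F_1,\dots,F_{N-1}$.

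\begin{lemma}\label{L:compact}
Let $\Omega$ be $B$ or $\R^d$, and let $\Omega_n\subset\R^d$ be sets such that each compact subset of $\Omega$ lies in $\Omega_n$ for all large $n$. Suppose $f_n$ has an $(N,\lambda)$-chain on $\Omega_n$ and $f_n\to f$ locally uniformly in $\Omega$. After adding constants to the intermediate maps and passing to a subsequence, these chains converge locally uniformly to an $(N,\lambda)$-chain for $f$ on $\Omega$.
\end{lemma}
\begin{proof}
Normalise the intermediate maps to vanish at $0$ and apply the Arzel\`a--Ascoli theorem. The inequalities in Definition \ref{D:chain} pass to the limit.
\end{proof}

\subsection{A branched cover}

Define $\Theta\colon\R^d\to\R^d$ by
\[
\Theta(x,re^{i\theta},z)=(x,re^{3i\theta},z).
\]
This map is $3$-Lipschitz and is the identity on $Z$. It restricts to a threefold covering of $\R^d\setminus Z$ by itself, whose local inverses have derivatives of norm one. Moreover,
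\begin{equation}\label{E:toZ}
|\Theta(\xi)-\xi'|=|\xi-\xi'|\quad\text{for $\xi\in\R^d$ and $\xi'\in Z$.}
\end{equation}
The preimage of $P$ consists of the three planes $P_j=\R^k\times\{p_j\}$, where $p_j=(e^{2\pi ij/3},0)$ and $j=0,1,2$.

\begin{lemma}\label{L:lift}
Let $C$ be a convex subset of a Euclidean space and let $u\colon C\to\R^d$ be Lipschitz. Suppose $\tilde u\colon C\to\R^d$ satisfies $\Theta\circ\tilde u=u$ and is continuous on $C\setminus u^{-1}(Z)$. Then $\Lip(\tilde u)\leq\Lip(u)$.
\end{lemma}
\begin{proof}
Let $a,b\in C$. If the segment $[a,b]$ misses $u^{-1}(Z)$, then along it $\tilde u$ is locally the composition of $u$ with a local inverse of $\Theta$. Hence $|\tilde u(a)-\tilde u(b)|\leq\Lip(u)|a-b|$. Otherwise choose $c\in[a,b]$ with $u(c)\in Z$. Then $\tilde u(c)=u(c)$, and \eqref{E:toZ} gives
\[
|\tilde u(a)-\tilde u(b)|\leq|u(a)-u(c)|+|u(c)-u(b)|\leq\Lip(u)|a-b|.\qedhere
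\]
\end{proof}

\subsection{Jacobian integrals}

Let $\omega$ be the pullback of the area form of $S^2$, normalised to have total mass one, under
\[
\R^d\setminus P_1\ni(x,y)\mapsto\frac{y-p_1}{|y-p_1|}.
\]
It is a closed $2$-form involving only $y$, and we use the same letter for the corresponding form on $\R^3\setminus\{p_1\}$. If $R$ is a planar polygon and $u\colon R\to\R^d\setminus P_1$ is Lipschitz, then $u^*\omega$ is defined almost everywhere and
\begin{equation}\label{E:area}
\Big|\int_Ru^*\omega\Big|\leq|R|\,\frac{\Lip(u)^2}{\dist(u(R),P_1)^2}.
\end{equation}
The integral vanishes if the $y$-component of $u$ depends on one variable only or takes values in a line. In particular it vanishes if $u(R)\subset P_0$ or $u(R)\subset Z$.

We use Stokes' theorem for Lipschitz maps in two forms. If $u$ maps a convex polytope in $\R^3$ into $\R^d\setminus P_1$, then the integrals of $u^*\omega$ over its oriented faces add up to zero. If $u$ maps a polygon $R$ into an open set on which $\omega=\mathrm{d}\eta$ with $\eta$ smooth, then $\int_Ru^*\omega=\int_{\partial R}u^*\eta$. Both follow from the smooth case by mollification and the weak$^*$ continuity of determinants \cite[Theorem 2.16]{AFP}.

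Finally, we need the classical fact that the complement in $S^d$ of a topologically embedded closed disc of any dimension has trivial reduced homology \cite[Proposition 2B.1]{Hatcher}.

\begin{lemma}\label{L:exact}
Let $\Sigma\subset\R^d$ be the image of a proper continuous injection of $\R^k\times[0,\infty)$. Then every smooth closed $2$-form on $\R^d\setminus\Sigma$ is exact.
\end{lemma}
\begin{proof}
The injection extends to the one-point compactifications, so $\Sigma\cup\{\infty\}$ is an embedded closed disc in $S^d$. Apply the fact just quoted and de Rham's theorem.
\end{proof}

\section{The winding of a straight map}\label{S:winding}

We attach to each straight map a function of $T\geq0$, well defined up to a bounded error. The goal of this section is Proposition \ref{P:invariance}, which compares these functions for consecutive members of a chain.

\subsection{Flows and arcs}

\begin{lemma}\label{L:flow}
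Let $F$ be straight, with linear map $A$. There is a unique Lipschitz map $(s,\xi)\mapsto\Phi^F_s(\xi)$ from $\R\times\R^d$ to $\R^d$ such that $\Phi^F_0=\Id$ and
\begin{equation}\label{E:flow}
F\circ\Theta\circ\Phi^F_s=F\circ\Theta+sAe_1.
\end{equation}
It satisfies $\Phi^F_{s+s'}=\Phi^F_s\circ\Phi^F_{s'}$, and $\Phi^F_s(\xi)=\xi+se_1$ for $\xi\in P_0\cup P_1\cup Z$. Moreover,
\begin{equation}\label{E:dist}
\dist(\Phi^F_s(\xi),P_1)\geq\dist(\xi,P_1)/\Lip(\Phi^F)\quad\text{for all $s$ and $\xi$.}
\end{equation}
\end{lemma}
\begin{proof}
Consider the Lipschitz map $u(s,\xi)=F^{-1}(F(\Theta(\xi))+sAe_1)$. Equation \eqref{E:flow} says that $\Theta\circ\Phi^F=u$. The set $F(Z)$ is invariant under translation by multiples of $Ae_1$, so $u(s,\xi)\in Z$ exactly when $\xi\in Z$. The homotopy lifting property gives a unique continuous lift on $\R\times(\R^d\setminus Z)$ with $\Phi^F_0=\Id$. On $\R\times Z$ we must set $\Phi^F=u$. The resulting map is Lipschitz by Lemma \ref{L:lift}.

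The group law follows from uniqueness of lifts. So does the formula on $P_0\cup P_1\cup Z$, since there $u(s,\xi)=\Theta(\xi+se_1)$. Finally, $\Phi^F_{-s}$ is the inverse of $\Phi^F_s$ and preserves $P_1$, which gives \eqref{E:dist}.
\end{proof}

\begin{definition}
An \emph{arc} is a Lipschitz map $c\colon[0,1]\to\R^d\setminus P_1$ with $c(0)\in P_0$ and $c(1)\in Z$. The \emph{winding} of a straight map $F$ along an arc $c$ is
\[
W_F(c,T)=\int_{[0,T]\times[0,1]}u^*\omega,\qquad\text{where $u(s,t)=\Phi^F_s(c(t))$ and $T\geq0$.}
\]
\end{definition}

An arc need not be injective, and it may meet $Z$ before its end. Since $\Phi^{\Id}_s$ is the translation by $se_1$, we have $W_{\Id}=0$.

\begin{lemma}\label{L:arcs}
Let $F$ be straight. Let $\mathcal C$ be a set of arcs which is compact in the uniform topology and has uniformly bounded Lipschitz constants. Then
\[
\sup\{|W_F(c,T)-W_F(c',T)|:c,c'\in\mathcal C,\ T\geq0\}<\infty.
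\]
\end{lemma}
\begin{proof}
Suppose first that $J\colon[0,1]^2\to\R^d\setminus P_1$ is Lipschitz, that each $J(v,\cdot)$ is an arc, and that $J(0,\cdot)=c$ and $J(1,\cdot)=c'$. Apply Stokes' theorem to $(s,v,t)\mapsto\Phi^F_s(J(v,t))$ on $[0,T]\times[0,1]^2$. The faces $t=0$ and $t=1$ are mapped into $P_0$ and $Z$ and contribute nothing. The faces $v=0$ and $v=1$ give the two windings. On the faces $s=0$ and $s=T$ we use \eqref{E:area} and \eqref{E:dist}. We obtain
\begin{equation}\label{E:homotopy}
|W_F(c,T)-W_F(c',T)|\leq2\Lip(\Phi^F)^4\,\frac{\Lip(J)^2}{\dist(J([0,1]^2),P_1)^2}.
\end{equation}

Such a $J$ exists for any two arcs. Indeed, join their initial points by a segment in $P_0$ and their end points by a segment in $Z$. The resulting Lipschitz loop lies in the simply connected open set $\R^d\setminus P_1$. It therefore bounds a continuous square in this set, and by approximation a Lipschitz one. This proves the lemma for finite $\mathcal C$.

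In general, all arcs in $\mathcal C$ stay at distance at least $2\varepsilon$ from $P_1$, for some $\varepsilon>0$. Choose a finite subset of $\mathcal C$ which is $\varepsilon$-dense. Each $c\in\mathcal C$ is joined to a member of this subset by the linear homotopy. That homotopy consists of arcs, because $P_0$ and $Z$ are convex and it stays at distance at least $\varepsilon$ from $P_1$. Its Lipschitz constant is bounded independently of $c$, so \eqref{E:homotopy} finishes the proof.
\end{proof}

\subsection{Behaviour of the winding under one factor}

By Lemma \ref{L:arcs} we are free to choose the arc. We choose the one corresponding to a shortest segment between $F(P)$ and $F(Z)$. Its images under the next factor will be too short to reach a certain half-space bounded by $P_1$, and off that half-space $\omega$ is exact.

\begin{proposition}\label{P:invariance}
Let $F$ and $F'$ be straight, and suppose that $g=F'\circ F^{-1}$ satisfies $\Lip(g)\Lip(g^{-1})<3$. Then for every arc $c$,
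\[
\sup_{T\geq0}|W_F(c,T)-W_{F'}(c,T)|<\infty.
\]
\end{proposition}
\begin{proof}
Let $A,A'$ be the linear maps and $\Phi,\Phi'$ the flows of $F,F'$. Put
\[
r=\dist(F(P),F(Z)),\qquad r'=\dist(F'(P),F'(Z)),\qquad\Lambda=\Lip(g)\,r.
\]
Both $F(P)$ and the closed set $F(Z)$ are invariant under translations by $A\R^k$. Hence $r$ is the distance from the point $a=F(0,p)$ to $F(Z)$. It is positive and is attained at some $b\in F(Z)$. Since $r\leq\Lip(g^{-1})r'$, we have
\begin{equation}\label{E:short}
\Lambda<3r'.
\end{equation}

\emph{Step 1: a compact family of curves.} Let $\alpha(t)=a+t(b-a)$ for $t\in[0,1]$. Then $\alpha(t)\notin F(Z)$ for $t<1$ and $\alpha(t)\notin F(P)$ for $t>0$. Let $c$ be the lift of $F^{-1}\circ\alpha$ under $\Theta$ with $c(0)=(0,p_0)$. It is an arc by Lemma \ref{L:lift}. By Lemma \ref{L:arcs} it suffices to treat this $c$.

Let $\mathcal C$ be the set of continuous $\gamma\colon[0,1]\to\R^d$ with
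\[
\gamma(0)=c(0),\qquad\gamma(1)=c(1),\qquad\Lip(F'\circ\Theta\circ\gamma)\leq\Lambda.
\]
By Lemma \ref{L:lift} these curves are uniformly Lipschitz, and so $\mathcal C$ is compact in the uniform topology. The curves
\[
c_s=\Phi'_{-s}\circ\Phi_s\circ c,\qquad s\in\R,
\]
belong to $\mathcal C$. Indeed, the two flows agree on $P_0\cup Z$, so the end points are fixed. Also, \eqref{E:flow} gives
\[
F'(\Theta(c_s(t)))=g(\alpha(t)+sAe_1)-sA'e_1,
\]
which is $\Lambda$-Lipschitz in $t$.

\emph{Step 2: a half-space in the cover.} Adding a constant to $F'$ does not change $\Phi'$ or $\mathcal C$. We may thus assume that $F'(P)$ is the linear subspace $V=A'\R^k$. Let $\Pi$ be the orthogonal projection onto $V^\perp$. Then $|\Pi|\geq r'$ on $F'(Z)$. Put $b'=\Pi(F'(c(1)))$, so that $|b'|\geq r'$, and let $n=-b'/|b'|$. Consider the proper Lipschitz injection
\[
u\colon V\times[0,\infty)\to\R^d,\qquad u(v,\mu)=(F')^{-1}(v+\mu n).
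\]
Since $F'(Z)$ is invariant under $V$, the set $u^{-1}(Z)$ has the form $V\times I$ with $I\subset[r',\infty)$ closed. Its complement is a disjoint union of relatively open convex slabs, and on each slab we choose a continuous lift $\tilde u$ of $u$. On the slab containing $V\times\{0\}$ we choose the lift which maps $V\times\{0\}$ onto $P_1$. On $V\times I$ we put $\tilde u=u$.

By Lemma \ref{L:lift} the map $\tilde u$ is continuous. It is injective and proper because $\Theta\circ\tilde u=u$ is. Let $\Sigma\supset P_1$ be its image. By Lemma \ref{L:exact} there is a smooth $1$-form $\eta$ on $\R^d\setminus\Sigma$ with $\mathrm{d}\eta=\omega$.

\emph{Step 3: the curves in $\mathcal C$ avoid $\Sigma$.} The open set $O=(F')^{-1}(\{|\Pi|<r'\})$ is homeomorphic to a convex set, contains $P$ and misses $Z$. Hence $\Theta^{-1}(O)$ is the disjoint union of three open sheets $O_j\supset P_j$. The set $\Sigma\cap\Theta^{-1}(O)=\tilde u(V\times[0,r'))$ is connected and contains $P_1$, so it lies in $O_1$. In particular, $\Sigma\cap O_0=\emptyset$.

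Let $\gamma\in\mathcal C$ and $\beta=\Pi\circ F'\circ\Theta\circ\gamma$. This is a curve from $0$ to $b'$ of length at most $\Lambda$. Let $t_0$ be the first time at which $|\beta|=r'$. Then $\gamma([0,t_0))\subset O_0$. Suppose that $\gamma(t_1)\in\Sigma$. Then $t_1\geq t_0$ and $\beta(t_1)=\mu n$ for some $\mu\geq0$. The length of $\beta$ is therefore at least
\[
|\beta(t_0)|+|\beta(t_1)-\beta(t_0)|+|b'-\beta(t_1)|\geq r'+(r'-\mu)+(r'+\mu)=3r',
\]
contrary to \eqref{E:short}.

It follows that all members of $\mathcal C$ are arcs and that their images lie in one compact subset of $\R^d\setminus\Sigma$. As their lengths are bounded, $\sup_{\gamma\in\mathcal C}|\int_\gamma\eta|<\infty$.

\emph{Step 4: comparison of the windings.} Apply Stokes' theorem to the Lipschitz map
\[
(s,s',t)\mapsto\Phi'_{s'}(c_s(t))\in\R^d\setminus P_1
\]
on the prism $\{0\leq s'\leq s\leq T\}\times[0,1]$. The triangular faces are mapped into $P_0$ and $Z$ and contribute nothing. On the face $s'=s$ the map is $\Phi_s(c(t))$, which gives $W_F(c,T)$. The face $s=T$ gives $W_{F'}(c_T,T)$. The face $s'=0$ is mapped into $\R^d\setminus\Sigma$ and the end points of $c_s$ are fixed, so it gives $\int_{c_T}\eta-\int_{c_0}\eta$. Thus
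\[
W_F(c,T)=W_{F'}(c_T,T)+\int_{c_T}\eta-\int_{c_0}\eta.
\]
The last two terms are bounded by Step 3. Since $c_T$ and $c=c_0$ lie in $\mathcal C$, Lemma \ref{L:arcs} shows that $W_{F'}(c_T,T)-W_{F'}(c,T)$ is bounded too.
\end{proof}

\section{A periodic diffeomorphism with unbounded winding}\label{S:G}

\subsection{Pushing one point around another}

Let $\Delta=(\frac12,\frac32)\times(-\pi,3\pi)\times(-\frac12,\frac12)$, with points $q=(\rho,\theta,z)$. Put $q_0=(1,0,0)$ and $q_1=(1,2\pi,0)$. Choose a smooth map
\[
\zeta\colon[0,1]^2\to\Delta\setminus\{q_1\},
\]
equal to $q_0$ near the boundary of the square, which represents a generator of $\pi_2(\Delta\setminus\{q_1\})\cong\Zb$. Let $\varepsilon>0$ be such that the image of $\zeta$ has distance greater than $3\varepsilon$ from $\partial\Delta\cup\{q_1\}$. Let $\vartheta$ be a smooth function on $\R^3$, equal to $1$ on $B(0,\varepsilon)$ and supported in $B(0,2\varepsilon)$. With $\zeta=\zeta(s,\tau)$, define
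\[
X_{s,\tau}(q)=\tfrac12\operatorname{curl}_q\big(\vartheta(q-\zeta)\,\partial_\tau\zeta\times(q-\zeta)\big).
\]
This vector field is divergence free and equals $\partial_\tau\zeta$ on $B(\zeta,\varepsilon)$. Let $H_{s,\tau}$ be its flow in the variable $\tau$, with $H_{s,0}=\Id$. These are volume preserving diffeomorphisms of $\Delta$, smooth in $(s,\tau)$, and
\begin{enumerate}
\item they are supported in a fixed compact subset of $\Delta\setminus\{q_1\}$,
\item $H_{s,\tau}(q)=q+\zeta(s,\tau)-q_0$ for $|q-q_0|<\varepsilon$,
\item $H_{s,\tau}=\Id$ for $s$ near $0$ and near $1$.
\end{enumerate}
In particular, $H_{s,1}$ is the identity near both $q_0$ and $q_1$.

\subsection{Winding the box around the plane $Z$}

Define $\iota(q)=(\sqrt\rho\,e^{i\theta},z)$ and
\[
\Xi\colon(0,1)\times\Delta\to\R\times\R^3,\qquad\Xi(s,q)=(s+\theta,\iota(q)).
\]
The map $\Xi$ has constant nonzero Jacobian. It is injective, since changing $\theta$ by a nonzero multiple of $2\pi$ cannot be compensated by a change of $s\in(0,1)$. Its image lies in $(-11,11)^4$.

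For $\tau\in[0,1]$ define a diffeomorphism $G_\tau$ of the cell $[-12,12]^4$ by
\[
G_\tau(\Xi(s,q))=\Xi(s,H_{s,\tau}^{-1}(q)),
\]
and by the identity outside the image of $\Xi$. Extend it to $\R^4$ so that it commutes with translations by $24\Zb^4$. We regard $G_\tau$ as a map of $\R^d$ which acts on $(x_1,y)$ and leaves $x_2,\dots,x_k$ unchanged. Then $G_\tau$ is a smooth isotopy of volume preserving diffeomorphisms with $G_0=\Id$. There is a constant $L_0$, independent of $d$ and $\tau$, such that each $G_\tau$ is $L_0$-biLipschitz. We put $G=G_1$.

We have $\iota^{-1}(p)=\{q_0,q_1\}$ and $\iota(\Delta)\cap\ell=\emptyset$. Hence the support of $G$ in the central cell projects to a compact subset $K$ of $\{|w|<2,\ |z|<1\}$ which misses $\ell\cup\{p\}$. The set $Y=\R^3\setminus(K+24\Zb^3)$ is open and periodic, and
\begin{equation}\label{E:Y}
\ell\cup\{p\}\subset Y,\qquad G=\Id\text{ on }\R^k\times Y.
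\end{equation}
In particular, $G$ is straight.

\begin{lemma}\label{L:linear}
Let $c$ be the arc with $x=-12e_1$, $w=1-t$ and $z=0$. Then $|W_G(c,24m)|=m$ for every $m\in\N$.
\end{lemma}
\begin{proof}
The variables $x_2,\dots,x_k$ play no role and we omit them. Each $G_\tau$ is the identity near $Z$, so the isotopy lifts to an isotopy $\tilde G_\tau$ with $\Theta\circ\tilde G_\tau=G_\tau\circ\Theta$ and $\tilde G_0=\Id$. Write $\tilde G=\tilde G_1$. It commutes with translation by $24e_1$, and it fixes the image of $c$, which lies over the boundary of a cell. By uniqueness in Lemma \ref{L:flow},
\[
\Phi^G_s(\xi)=\tilde G^{-1}(\tilde G(\xi)+se_1).
\]
Consequently $W_G(c,24m)=m\int u^*\omega$, where
\[
u(x_1,t)=\tilde G^{-1}(x_1,1-t,0),\qquad(x_1,t)\in[-12,12]\times[0,1].
\]

The map $\Xi$ has three lifts with disjoint images, namely
\[
\Xi_j(s,q)=(s+\theta,\iota_j(q)),\qquad\iota_j(q)=(\sqrt\rho\,e^{i(\theta+2\pi j)/3},z),\qquad j\in\{-1,0,1\},
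\]
and $\tilde G^{-1}(\Xi_j(s,q))=\Xi_j(s,H_{s,1}(q))$. The argument of $w$ ranges over $(-\pi,\frac\pi3)$ on $\iota_{-1}(\Delta)$, over $(-\frac\pi3,\pi)$ on $\iota_0(\Delta)$, and over $(\frac\pi3,\frac{5\pi}3)$ on $\iota_1(\Delta)$. So $\iota_0$ is an embedding with $\iota_0(q_1)=p_1$, whereas $p_1\notin\iota_{-1}(\Delta)$.

The strip $\{(x_1,1-t,0)\}$ has argument $0$ and misses the image of $\Xi_1$. It meets the images of $\Xi_0$ and $\Xi_{-1}$ in the points $\Xi_j(s,\alpha_j(t))$, where $0<s<1$, $(1-t)^2>\frac12$ and
\[
\alpha_0(t)=((1-t)^2,0,0),\qquad\alpha_{-1}(t)=((1-t)^2,2\pi,0).
\]
Elsewhere the $y$-component of $u$ is $(1-t,0)$, and $u^*\omega=0$. Choose $t_*<1-2^{-1/2}$ such that all $H_{s,\tau}$ fix the points of $\Delta$ with $\rho\leq(1-t_*)^2$. Define
\[
U_j(s,\tau,t)=\iota_j(H_{s,\tau}(\alpha_j(t)))\quad\text{on $[0,1]^2\times[0,t_*]$},\qquad j\in\{-1,0\}.
\]
Then $\int u^*\omega=I_0+I_{-1}$, where $I_j$ is the integral of $U_j^*\omega$ over the face $\tau=1$.

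Both maps $U_j$ avoid $p_1$. For $j=-1$ this is because $p_1\notin\iota_{-1}(\Delta)$. For $j=0$ it is because $\alpha_0$ avoids $q_1$, which is fixed by every $H_{s,\tau}$. On the faces $s=0$, $s=1$, $\tau=0$ and $t=t_*$, the map $U_j$ depends on $t$ only. By Stokes' theorem, $I_j$ is therefore equal, up to sign, to the integral over the face $t=0$. There $U_{-1}=\iota_{-1}(q_1)$ is constant, so $I_{-1}=0$. On the same face $U_0=\iota_0\circ\zeta$, which has degree $\pm1$ around $p_1$. So $I_0=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:periodic}]
Suppose $F_0,\dots,F_N$ is an $(N,\lambda)$-chain for $G$ on $\R^d$ consisting of straight maps, with $\lambda<\sqrt3$. Each $g_i=F_i\circ F_{i-1}^{-1}$ satisfies $\Lip(g_i)\Lip(g_i^{-1})\leq\lambda^2<3$. Applying Proposition \ref{P:invariance} $N$ times, we find that $W_G(c,T)=W_G(c,T)-W_{\Id}(c,T)$ is bounded in $T$. This contradicts Lemma \ref{L:linear}.
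\end{proof}

\section{Iterative construction of maps without short chains}\label{S:iteration}

In this section $N$ and $\lambda<\sqrt3$ are fixed, and ``chain'' means $(N,\lambda)$-chain. Following \cite{DKK, Takac}, we identify a chain with the single map
\[
h=(F_1,\dots,F_N)\colon\Omega\to\R^{dN}.
\]
We write $\D_xh$ for its derivative in the variables $x$, and use the Hilbert--Schmidt norm. Then
\begin{equation}\label{E:bound}
|\D_xh|^2\leq kN\lambda^{2N}\quad\text{almost everywhere.}
\end{equation}
By \eqref{E:Y} we can fix a smooth, nonnegative, $24\Zb^3$-periodic function $\psi$ on $\R^3$ with mean value one, such that $\spt\psi\subset Y$ and $\psi>0$ on $\ell\cup\{p\}$.

\subsection{A quantitative obstruction and its insertion at small scales}

Let $Q_R=[-R,R]^d$.

\begin{lemma}\label{L:gap}
There are $R\in24\N$ and $\kappa>0$ such that every chain $h$ for $G$ on $Q_R$ and every $dN\times k$ matrix $M$ satisfy
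\[
\int_{Q_R}\psi(y)\,|\D_xh-M|^2\geq\kappa|Q_R|.
\]
\end{lemma}
\begin{proof}
Otherwise there are chains $h_n$ for $G$ on $Q_{24n}$ and matrices $M_n$ with
\[
\int_{Q_{24n}}\psi(y)\,|\D_xh_n-M_n|^2\leq\frac1n.
\]
The $M_n$ are bounded by \eqref{E:bound}. By Lemma \ref{L:compact} we may assume that $M_n\to M$ and that $h_n$ converges locally uniformly to a chain $h$ for $G$ on $\R^d$. On the open set $\R^k\times\{\psi>0\}$ we have $\D_xh_n\to M$ in $L^2_{\mathrm{loc}}$, so $\D_xh=M$ there. Since $h$ is continuous,
\[
h(x,y)=h(0,y)+Mx\quad\text{whenever $\psi(y)>0$.}
\]
Thus every member of the chain $h$ is straight, contrary to Theorem \ref{T:periodic}.
\end{proof}

We now set $L=2L_0$. This is the constant of Theorem \ref{T:uniform}; it does not depend on $N$ or $\lambda$.

\begin{lemma}\label{L:insert}
Let $U\subset\R^d$ be open and $S\subset U$ compact. There is a neighbourhood $U'\subset U$ of $S$ with the following property. For all small $\delta>0$ there is a smooth, volume preserving, $L$-biLipschitz diffeomorphism $u_\delta$, supported in $U$, such that
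\[
\|u_\delta-\Id\|_\infty\leq48\delta\qquad\text{and}\qquad u_\delta(\xi)=\delta G(\xi/\delta)\ \text{ for $\xi\in U'$.}
\]
\end{lemma}
\begin{proof}
Choose $\chi\in C_c^\infty(U)$ with $0\leq\chi\leq1$ and $\chi=1$ on a neighbourhood of the closure of some bounded neighbourhood $U'$ of $S$. Split $\xi$ into $\xi'=(x_1,y)\in\R^4$ and $\xi''=(x_2,\dots,x_k)$. If $\xi'$ lies in the cell $\delta(m+[-12,12]^4)$ with $m\in24\Zb^4$, put
\[
u_\delta(\xi)=\delta G_\tau(\xi/\delta),\qquad\text{where $\tau=\chi(\delta m,\xi'')$.}
\]
For fixed $\xi''$ this is a diffeomorphism of each cell, equal to the identity near its boundary. So $u_\delta$ is a smooth diffeomorphism which moves no point by more than the diameter $48\delta$ of a cell.

Its derivative is block triangular. The diagonal blocks are those of $\D G_\tau$, and the remaining block is $O(\delta\|\D\chi\|_\infty)$. Hence $\det\D u_\delta=1$, and for small $\delta$ both $\D u_\delta$ and its inverse have operator norm at most $2L_0$. The assertions about the support and about $U'$ hold for small $\delta$ because $G_0=\Id$ and $G_1=G$.
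\end{proof}

\subsection{The energy increment}

Let $\mathcal D$ be the set of smooth, volume preserving, $L$-biLipschitz diffeomorphisms of $\R^d$ supported in $B$. A pair $(f,\phi)$ is \emph{admissible} if $f\in\mathcal D$, the function $\phi\in C_c^\infty(B)$ is nonnegative with integral one, and $f=\Id$ on a neighbourhood of $\spt\phi$. For such a pair let
\[
E(f,\phi)=\inf\Big\{\int\phi\,|\D_xh|^2:\ h\text{ is a chain for $f$ on $B$}\Big\}.
\]

In the next proof the weight is concentrated on the set where the inserted copies of $G$ are the identity. This does not lose the energy already accumulated, because the factor by which we multiply the weight is independent of $x$.

\begin{proposition}\label{P:increment}
Suppose every member of $\mathcal D$ has a chain on $B$. Then for each admissible pair $(f,\phi)$ there is an admissible pair $(f',\phi')$ with
\[
E(f',\phi')\geq E(f,\phi)+\kappa/2.
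\]
\end{proposition}
\begin{proof}
Let $U\subset B$ be an open neighbourhood of $S=\spt\phi$ on which $f=\Id$, and take $U'$ and $u_\delta$ from Lemma \ref{L:insert}. The map $f_\delta=f\circ u_\delta$ equals $u_\delta$ on $U$ and $f$ elsewhere. As $f$ and $u_\delta$ have disjoint supports, $f_\delta\in\mathcal D$. Also $f_\delta\to f$ uniformly as $\delta\to0$.

Write $\psi_\delta(x,y)=\psi(y/\delta)$. Then $\psi_\delta\to1$ weak$^*$ in $L^\infty$, so $\int\phi\psi_\delta\to1$. Let $\phi_\delta=\phi\psi_\delta/\int\phi\psi_\delta$. Since $\spt\psi\subset Y$, the pair $(f_\delta,\phi_\delta)$ is admissible by \eqref{E:Y}. It suffices to show that
\begin{equation}\label{E:liminf}
\liminf_{\delta\to0}E(f_\delta,\phi_\delta)\geq E(f,\phi)+\kappa.
\end{equation}

Take a sequence $\delta\to0$ realising the lower limit, and chains $h_\delta$ for $f_\delta$ on $B$ which are within $\delta$ of the infimum. By Lemma \ref{L:compact} we may assume that $h_\delta$ converges locally uniformly to a chain $h$ for $f$. We expand
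\begin{equation}\label{E:expand}
\begin{split}
\int\phi\psi_\delta|\D_xh_\delta|^2={}&\int\phi\psi_\delta|\D_xh|^2+2\int\psi_\delta\langle\phi\,\D_xh,\D_x(h_\delta-h)\rangle\\
&+\int\phi\psi_\delta|\D_xh_\delta-\D_xh|^2.
\end{split}
\end{equation}

The first term on the right converges to $\int\phi|\D_xh|^2\geq E(f,\phi)$.

The second term converges to zero. Indeed, $\psi_\delta\D_x(h_\delta-h)$ is uniformly bounded, so by density in $L^1$ we may replace $\phi\,\D_xh$ by a smooth matrix field $X$ with compact support in $B$. Since $\psi_\delta$ does not depend on $x$,
\[
\int\psi_\delta\langle X,\D_x(h_\delta-h)\rangle=-\int\psi_\delta\langle\operatorname{div}_xX,h_\delta-h\rangle\to0.
\]

For the third term, consider those cubes $Q=\delta(m+Q_R)$, $m\in2R\Zb^d$, which meet $S$. For small $\delta$ they lie in $U'$. Both $G-\Id$ and $\psi$ are invariant under translation by $m$. Hence, if $F_i$ are the members of $h_\delta$, the maps
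\[
\xi\mapsto\delta^{-1}F_i(\delta(m+\xi))-m
\]
form a chain for $G$ on $Q_R$. Let $M_\delta$ be the function which on each of these cubes equals the average of $\D_xh$ over that cube. Lemma \ref{L:gap} gives
\[
\int\phi\psi_\delta|\D_xh_\delta-M_\delta|^2\geq\kappa\sum_Q|Q|\min_Q\phi\longrightarrow\kappa.
\]
The functions $M_\delta$ are uniformly bounded and converge to $\D_xh$ in $L^2(S)$. So the third term in \eqref{E:expand} has lower limit at least $\kappa$. This proves \eqref{E:liminf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:uniform}]
Suppose every member of $\mathcal D$ has a chain on $B$. By \eqref{E:bound} we then have $0\leq E(f,\phi)\leq kN\lambda^{2N}$ for every admissible pair. Admissible pairs exist, as we may take $f=\Id$. Repeated application of Proposition \ref{P:increment} contradicts the upper bound.
\end{proof}

\section{The factorisation problem in Euclidean space and on manifolds}\label{S:final}

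\begin{proof}[Proof of Theorem \ref{T:main}]
For $j\in\N$ let $\lambda_j=\sqrt3-\frac1{2j}$, and let $B_j$ be the ball with centre $2^{-j-1}e_1$ and radius $4^{-j-1}$. These balls have disjoint closures contained in $B$. Theorem \ref{T:uniform}, after a translation and a dilation, gives a smooth, volume preserving, $L$-biLipschitz diffeomorphism $f_j$ which is supported in $B_j$ and has no $(j,\lambda_j)$-chain on $B_j$.

Let $f=f_j$ on $B_j$ and $f=\Id$ elsewhere. The maps $f_1\circ\dots\circ f_j$ are $L$-biLipschitz, since the supports are disjoint, and they converge uniformly to $f$. So $f$ is an $L$-biLipschitz homeomorphism. It is smooth with Jacobian one away from $0$. It satisfies $|f(\xi)-\xi|=O(|\xi|^2)$, so it is differentiable at $0$.

Suppose $f$ has an $(N,\lambda)$-chain on a neighbourhood of $0$, with $\lambda<\sqrt3$. For large $j$ this neighbourhood contains $B_j$, and $j\geq N$ and $\lambda_j\geq\lambda$. Restriction then gives a $(j,\lambda_j)$-chain for $f_j$ on $B_j$, a contradiction. Finally, the partial compositions of a factorisation into $\lambda$-biLipschitz maps would form a chain, which proves the last assertion.
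\end{proof}

Because the obstruction is concentrated at a point, it does not depend on the ambient geometry.

\begin{corollary}\label{C:manifold}
Let $\mathcal M$ be a connected Riemannian manifold of dimension $d\geq4$. In the group of biLipschitz homeomorphisms of $\mathcal M$, let $\mathcal H$ be the subgroup generated by the maps with biLipschitz constant less than $\sqrt3$. Then there are continuum many everywhere differentiable biLipschitz homeomorphisms, all supported in one coordinate ball, which lie in distinct right cosets of $\mathcal H$. In particular, Problem \ref{Prob} has a negative answer on $S^d$.
\end{corollary}
\begin{proof}
Fix normal coordinates at a point $o\in\mathcal M$, and choose $j_0$ such that the balls $B_j$, $j\geq j_0$, lie in a compact coordinate ball. For an infinite set $I\subset\{j_0,j_0+1,\dots\}$, let $f_I$ be given in these coordinates by $f_j$ on $B_j$ for $j\in I$, and by the identity elsewhere. Take a family of continuum many such sets, any two of which have finite intersection.

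Let $I\neq I'$ belong to this family. The map $f_I\circ f_{I'}^{-1}$ fixes $o$ and agrees with $f_j$ on $B_j$ for infinitely many $j$. Suppose it lies in $\mathcal H$. Then it equals $g_N\circ\dots\circ g_1$, where all $g_i$ are $\lambda$-biLipschitz for some $\lambda<\sqrt3$. Express each $g_i\circ\dots\circ g_1$ in the given coordinates at $o$ and in normal coordinates at the image of $o$, using the given coordinates again for $i=N$. Near their centres these charts have biLipschitz constants arbitrarily close to one. We thus obtain an $(N,\lambda')$-chain on a neighbourhood of $0$ with $\lambda'<\sqrt3$. As in the preceding proof, this is impossible.
\end{proof}

\end{document}
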